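\documentclass[12pt]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\trdeg}{tr.deg}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

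\title[Jordan property via termination of adjunction]
{Jordan property for Cremona groups via termination of adjunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that a finite group of birational selfmaps of an
$n$-dimensional rationally connected variety in characteristic~$0$ has a normal
abelian subgroup whose index is bounded in terms of~$n$. The proof uses neither
the Minimal Model Program nor the boundedness of Fano varieties, and it gives
an explicit bound.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

The ground field $\Bbbk$ has characteristic $0$, and it is algebraically closed
except where we call it arbitrary. Varieties, and curves in particular, are
geometrically integral.

The Cremona group $\Cr_n(\Bbbk)=\Bir(\PP^n)$ contains $\GL_n(\Bbbk)$, and one
would like to know which properties of finite linear groups persist in the
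larger group. The basic such property is the following.

\begin{theorem}[{C.\,Jordan, see \cite[Theorem~36.13]{CR}}]
\label{theorem:Jordan}
Every finite subgroup of $\GL_N(\Bbbk)$ has a normal abelian subgroup whose
index is bounded by a number depending only on~$N$.
\end{theorem}

We write $I(N)$ for the least such number. It is a non-decreasing function
of~$N$.

\begin{definition}[{\cite[Definition~2.1]{Popov}}]
A group is \emph{Jordan} if its finite subgroups have normal abelian subgroups
of uniformly bounded index.
\end{definition}

J.-P.\,Serre showed that $\Cr_2(\Bbbk)$ is Jordan and asked about higher ranks
\cite[Theorem~5.3 and~6.1]{Serre}. Yu.\,Zarhin \cite{Zarhin} showed that
$\Bir(E\times\PP^1)$ is not Jordan when $E$ is an elliptic curve, so some
condition on the variety is needed. Rational connectedness turned out to be
sufficient.

\begin{theorem}[{Yu.\,Prokhorov and C.\,Shramov \cite[Theorem~1.8]{PS16}}]
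\label{theorem:PS}
Suppose that terminal Fano varieties of dimension $n$ form a bounded family.
Then the groups $\Bir(X)$, where $X$ runs over the rationally connected
varieties of dimension $n$ over arbitrary fields of characteristic $0$, are
Jordan with a common bound for the index.
\end{theorem}

The hypothesis, a case of the Borisov--Alexeev--Borisov conjecture, was later
proved by C.\,Birkar~\cite{Birkar}; see \cite{Kebekus} for an account of both
results. The proof of Theorem~\ref{theorem:PS} runs an equivariant Minimal
Model Program \cite{BCHM} and lifts invariant rationally connected subvarieties
through each of its steps. The lifting follows \cite{HM}. It requires
subadjunction, the connectedness theorem, rational connectedness of varieties
of Fano type, and the theorem of Graber, Harris and Starr~\cite{GHS}. For
$p$-groups there is a lighter approach through Chern numbers
\cite{Xu,Haution}, but for general finite groups we know of no earlier proof
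that avoids the boundedness of Fano varieties.

In this paper we prove the conclusion of Theorem~\ref{theorem:PS} without its
hypothesis and without the tools just listed. The deepest results that we use
are resolution of singularities and Kawamata--Viehweg vanishing. Set
\[
N_n=\binom{n(n+3)}{n},\qquad D_n=\bigl(n(n+2)\bigr)^n,\qquad
B(n)=\prod_{i=1}^{n} I(N_i)\,D_i .
\]

\begin{theorem}
\label{theorem:main}
Let $X$ be a rationally connected variety of dimension $n$ over an arbitrary
field of characteristic $0$, and let $G\subset\Bir(X)$ be a finite subgroup.
Then $G$ has an abelian subgroup of index at most $B(n)$ that can be generated
by $n$ elements, and a normal abelian subgroup of index at most $J(n)=B(n)!$.
\end{theorem}

\begin{corollary}
The group $\Cr_n(\Bbbk)$ is Jordan for every $n$.
\end{corollary}

The proof goes as follows. We start with a polarization preserved by $G$, and
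keep replacing it by the moving part of its adjoint system for as long as this
moving part is big. The process stops because $K_X$ is negative on a free
rational curve. By the vanishing theorem, the last polarization $M$ has bounded
Seshadri constants: every point lies on a curve whose degree is at most $n+2$
times its multiplicity at that point. Chains of such curves sweep out the fibers
of a $G$-equivariant rational map, and these fibers have bounded degree with
respect to $M$. This is done in Section~\ref{section:fibrations}, which takes the
place of both the Minimal Model Program and Birkar's theorem. In
Section~\ref{section:Jordan} we show by induction that a subgroup of bounded
index preserves a valuation of $\Bbbk(X)$ with residue field $\Bbbk$; such a
subgroup is abelian. A valuation does not depend on the birational model, so
nothing has to be lifted through birational maps.

Several ingredients are adapted from earlier work. Termination of adjunction on
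surfaces goes back to Castelnuovo and Enriques. Lemma~\ref{lemma:small} is
Demailly's criterion for separation of jets \cite{Demailly}, and
Lemma~\ref{lemma:differentiation} is a form of the differentiation lemma of Ein,
K\"uchle and Lazarsfeld~\cite{EKL}. Proposition~\ref{proposition:fibration}
combines the quotient by chains of curves (see \cite[\S IV.4]{Kollar}) with the
method by which Nadel \cite{Nadel} and Campana \cite{Campana} bounded the degree
of smooth Fano varieties of Picard number one. It is close to the results of
Nakamaye \cite{Nakamaye} and of Hwang and Keum \cite{HK}, who obtain fibrations
from small Seshadri constants. The induction on the base of a fibration, and the
use of semi-invariant sections together with a degree bound, come from
\cite[\S4]{PS16}. Semilinear actions on the generic fiber of a Mori fiber space
are used in \cite{PS14} and~\cite{Guld}. What we add is the observation that
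termination of adjunction supplies the small Seshadri constants equivariantly,
and that for an induction on valuations the fibers need only have bounded
degree. The three statements just named are proved below in full.

\section{Preliminaries}
\label{section:preliminaries}

Here we list the standard facts that we need and prove two elementary lemmas.
Group actions are not assumed to be faithful, and actions on function fields are
trivial on~$\Bbbk$. Line bundles are written additively.

If a finite group $G$ acts on a function field $\KK$, then $\KK$ has a smooth
projective model on which $G$ acts regularly. A non-zero $G$-invariant ideal
sheaf on such a model becomes invertible on another such model that dominates
it. Both facts follow from equivariant resolution \cite{AW}, applied to the
normalization in $\KK$ of a projective model of $\KK^G$ and to the blow up of the
ideal, respectively.

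Rational connectedness is understood as in \cite[\S IV.3]{Kollar}. It is preserved
by extensions of the ground field and passes to images under dominant rational
maps. A smooth projective rationally connected variety $X$ of positive dimension
carries a free rational curve $R$. This curve satisfies $K_X\cdot R<0$, and
$D\cdot R\ge 0$ for every effective divisor~$D$; see
\cite[\S II.3 and Theorem~IV.1.9]{Kollar}.

The Kawamata--Viehweg theorem says that $H^i(X,K_X+P)=0$ for $i>0$ if $P$ is a
nef and big line bundle on a smooth projective variety $X$
\cite[Theorem~4.3.1]{Lazarsfeld}. For a nef line bundle $M$ on a projective
variety $F$ of dimension $d$ one has
$h^0(F,mM)=(M^d)\,m^d/d!+O(m^{d-1})$; see \cite[Corollary~1.4.41]{Lazarsfeld}.

\medskip
We will use generic points in the sense of Weil~\cite{Weil}. Fix an algebraically
closed field $\Omega$ of infinite transcendence degree over $\Bbbk$. The subfields
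of $\Omega$ that we consider contain $\Bbbk$ and have finite transcendence degree
over it. Any $\Bbbk$-isomorphism between two of them extends to an automorphism
of $\Omega$, and the fixed field of $\Aut(\Omega/\EE)$ is $\EE$ for every such
subfield~$\EE$.

Let $X$ be a projective variety over $\Bbbk$. For $z\in X(\Omega)$, let
$\loc(z/\EE)$ be the smallest closed subset of $X_\Omega$ that contains $z$ and is
defined over the algebraic closure $\overline{\EE}$. It is irreducible of dimension
$\trdeg_{\EE}\EE(z)$. If $Z=\loc(z/\EE)$, we say that $z$ is \emph{generic on $Z$
over~$\EE$}. Every subvariety defined over $\overline{\EE}$ has such points, and
they form one orbit of $\Aut(\Omega/\overline{\EE})$. Every subvariety
$Z\subset X_\Omega$ has a smallest field of definition $\Bbbk_Z$, and an element of
$\Aut(\Omega/\Bbbk)$ preserves $Z$ if and only if it acts trivially on $\Bbbk_Z$.
(Embed $X$ in a projective space over $\Bbbk$; then $\Bbbk_Z$ is generated by the
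coefficients of the reduced echelon bases of the graded pieces of the ideal
of~$Z$.)

\begin{lemma}[{cf.\ \cite[\S2]{EKL}}]
\label{lemma:differentiation}
Let $F\subset X_\Omega$ be a subvariety of dimension $d$ defined over a subfield
$\LL$, and let $f_1,\ldots,f_N\in\LL(F)$. For a point $z$ generic on $F$ over $\LL$
and an integer $j\ge 0$, put
\[
W_j(z)=\Bigl\{c\in\Omega^N \Bigm|
\textstyle\sum_l c_lf_l \text{ vanishes on $F$ to order greater than $j$ at } z\Bigr\}.
\]
\begin{enumerate}
\item The subspace $W_j(z)$ is cut out by $\binom{j+d}{d}$ linear equations with
coefficients in~$\LL(z)$.
\item If $z'$ is another such point and $W_a(z)\subset W_0(z')$, then
$W_{a+j}(z)\subset W_j(z')$ for all $j\ge 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_d$ be a transcendence basis of $\LL(F)$ over $\LL$, and put
$\partial_i=\partial/\partial u_i$ and $f=(f_1,\ldots,f_N)$. Since $z$ is generic,
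$F$ is smooth at $z$ with local parameters $u_i-u_i(z)$. Hence $W_j(z)$ is the
annihilator of the subspace $P_j(z)\subset\Omega^N$ spanned by the vectors
$(\partial^\alpha f)(z)$ with $|\alpha|\le j$. This proves~(1).

Let the $\LL$-derivations $\delta$ of $\Omega$ act on $\Omega^N$ coordinatewise.
For a subspace $P\subset\Omega^N$, let $P^+$ be the span of $P$ and all the sets
$\delta(P)$. For $h\in\LL(F)$ the chain rule gives
\[
\delta\bigl(h(z)\bigr)=\sum_i\delta\bigl(u_i(z)\bigr)\,(\partial_ih)(z).
\]
The values $\delta(u_i(z))$ can be prescribed arbitrarily, because the $u_i(z)$ are
algebraically independent over $\LL$ and the characteristic is $0$. Therefore
$P_j(z)^+=P_{j+1}(z)$, and the same holds for~$z'$. The operation $P\mapsto P^+$
preserves inclusions. Applying it $j$ times to $P_0(z')\subset P_a(z)$ gives
$P_j(z')\subset P_{a+j}(z)$, which is~(2).
\end{proof}

All valuations are trivial on $\Bbbk$, and two valuations with the same ring are
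identified. Let $\KK$ be the function field of an $n$-dimensional variety. We call
a valuation of $\KK$ \emph{full} if its residue field is $\Bbbk$ and its value group
is isomorphic to $\ZZ^n$ as an abstract group. A valuation has at least one and at
most $e$ extensions to a field extension of degree $e$, and each of them has finite
residue degree and finite ramification index \cite[Chapter~VI, \S11]{ZS}. In
particular, these extensions of a full valuation are full.

The next lemma is a special case of classical ramification theory
(cf.\ \cite[Chapter~VI, \S12]{ZS}).

\begin{lemma}
\label{lemma:abelian}
Let $A\subset\Aut(\KK/\Bbbk)$ be a finite group that preserves the ring of a full
valuation $v$. Then $v(g(f))=v(f)$ for all $g\in A$ and $f\in\KK^*$, and $A$ embeds
into~$(\Bbbk^*)^n$.
\end{lemma}

\begin{proof}
Let $g$ have order $r$. The values of $g^{i+1}(f)/g^i(f)$ for $0\le i<r$ all have
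the same sign, and their sum is zero. So they are all zero.

Let $\chi_g(f)\in\Bbbk^*$ be the residue of $g(f)/f$; it is multiplicative in $f$.
The group $A$ acts trivially on the residue field $\Bbbk$. Hence $\chi_g(f)=1$ when
$v(f)=0$, and $\chi_{gh}=\chi_g\chi_h$. Thus $g\mapsto\chi_g$ is a homomorphism from
$A$ to $\Hom(v(\KK^*),\Bbbk^*)\cong(\Bbbk^*)^n$. An element $g\neq 1$ is a
$\Bbbk$-linear operator of finite order on $\KK$, so it has an eigenvector $f$ with
eigenvalue $\zeta\neq 1$. Then $\chi_g(f)=\zeta$, so the homomorphism is injective.
\end{proof}

\section{Fibrations of bounded degree}
\label{section:fibrations}

The goal of this section is to construct an equivariant rational fibration whose
generic fiber has positive dimension and bounded degree. We first choose the
polarization. A linear system will be called \emph{generically finite} if it is
non-empty and the rational map that it defines is generically finite onto its
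image.

\begin{lemma}
\label{lemma:adjunction}
Let a finite group $G$ act on a smooth projective rationally connected variety $X$
of positive dimension. Then there are a smooth projective $G$-variety $X'$, an
equivariant birational morphism $\mu\colon X'\to X$, and a big, globally generated,
$G$-linearized line bundle $M$ on $X'$, such that $|K_{X'}+M|$ is not generically
finite.
\end{lemma}

\begin{proof}
Consider the triples $(X',\mu,M)$ that satisfy all the conditions except possibly
the last one. They exist: take $X'=X$ and pull back a very ample line bundle from
$X/G$. Fix a free rational curve $R$ on $X$. The number $\mu_*M\cdot R$ is a
non-negative integer, and we choose a triple for which it is minimal.

Suppose that $|K_{X'}+M|$ is generically finite. Let $\nu\colon X''\to X'$ be an
equivariant resolution of its base ideal. The global sections of
$\nu^*(K_{X'}+M)$ generate an invertible subsheaf $M'$, which is big, globally
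generated and $G$-linearized. Since $\nu^*(K_{X'}+M)-M'$ is effective, we get
\[
(\mu\nu)_*M'\cdot R\le (K_X+\mu_*M)\cdot R<\mu_*M\cdot R .
\]
This contradicts minimality.
\end{proof}

\begin{lemma}[{cf.\ \cite{Demailly}, \cite[\S5.1]{Lazarsfeld}}]
\label{lemma:small}
Let $M$ be a nef and big line bundle on a smooth projective variety $X$ of dimension
$n\ge 1$, and suppose that $|K_X+M|$ is not generically finite. Then every point
$x\in X$ lies on a curve $C$ with $M\cdot C\le (n+2)\mult_xC$.
\end{lemma}

\begin{proof}
Let $b\colon\tilde X\to X$ be the blow up of $x$, with exceptional divisor $E$
(so $E=x$ if $n=1$). If there is no such curve, then $b^*M-(n+2)E$ is nef. The
divisor $P=b^*M-(n+1)E$ is a positive combination of this divisor and $b^*M$, so it
is nef and big. We have $K_{\tilde X}+P=b^*(K_X+M)-2E$, and Kawamata--Viehweg
vanishing gives
\[
H^1\bigl(X,\OO_X(K_X+M)\otimes\mm_x^2\bigr)=0 .
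\]
Hence the map given by $|K_X+M|$ is defined at $x$ and has injective differential
there. So it is generically finite, a contradiction.
\end{proof}

We now assemble these curves into a fibration. In the next statement $\LL$ is the
function field of the base, and $F$ is the closure of the generic fiber.

\begin{proposition}
\label{proposition:fibration}
Let a finite group $G$ act on a projective variety $X$ with function field $\KK$.
Let $M$ be a $G$-linearized line bundle on $X$, and let $t$ be a positive integer.
Suppose that a point $x\in X(\Omega)$, generic over $\Bbbk$, lies on a curve
$C\subset X_\Omega$ with $M\cdot C\le t\mult_xC$. Then there are a $G$-invariant
subfield $\Bbbk\subset\LL\subset\KK$ and a subvariety $F\subset X_\LL$ of dimension
$d\ge 1$, such that the projection $F\to X$ induces an isomorphism of $\LL$-algebras
$\KK\cong\LL(F)$, and
\begin{equation}
\label{equation:sections}
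h^0(F,mM)\le\binom{dtm+d}{d}\qquad\text{for all } m\ge 1 .
\end{equation}
\end{proposition}

\begin{proof}
Say that a curve $C\subset X_\Omega$ is \emph{small at $z$} if $z\in C$ and
$M\cdot C\le t\mult_zC$. A \emph{chain from $x_0$} is a sequence of points
$x_0,\ldots,x_r\in X(\Omega)$, $r\ge 0$, with the following property. Put
$Z_i=\loc(x_i/\Bbbk(x_0))$. Then for each $i\ge 1$ there is a curve $C_i$, small at
$x_{i-1}$, such that
\[
x_i\in C_i\subset Z_i,\qquad C_i\not\subset Z_{i-1}.
\]
Since $x_{i-1}\in Z_i$, we have $\{x_0\}=Z_0\subsetneq Z_1\subsetneq\ldots\subsetneq Z_r$.
We call $Z_r$ the \emph{span} of the chain; its dimension is at least $r$. Both $G$
and $\Aut(\Omega/\Bbbk)$ take chains to chains and spans to spans.

Choose a chain $x=x_0,\ldots,x_r=y$ whose span $F=Z_r$ has the largest dimension
$d$ among all chains from $x$. Then $r\le d$.

\smallskip
\emph{Step 1: the span of every chain from $y$ lies in $F$.}
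Suppose that a curve $C$ is small at $y$ and is not contained in $F$. Take a point
$x_{r+1}$ generic on $C$ over a field of definition of $C$ that contains $\Bbbk(x)$.
Then $C\subset\loc(x_{r+1}/\Bbbk(x))$, so $x_0,\ldots,x_{r+1}$ is a chain with a
larger span, which is impossible. In particular $d\ge 1$, since otherwise $y=x$,
and there is a curve small at $x$. Conjugating over $\overline{\Bbbk(x)}$, we obtain:
\begin{equation}
\label{equation:closed}
\text{if } \loc(z/\Bbbk(x))=F, \text{ then every curve small at $z$ lies in } F.
\end{equation}

Let $y=y_0,\ldots,y_s$ be a chain, and put $Z_i'=\loc(y_i/\Bbbk(y))$. After applying
an automorphism of $\Omega$ over $\overline{\Bbbk(y)}$, which does not change the
$Z_i'$, we may assume that the fields $\Bbbk(y_0,\ldots,y_s)$ and $\Bbbk(x,y)$ are
algebraically independent over $\Bbbk(y)$. Then
\[
y\in Z_i'=\loc(y_i/\Bbbk(x,y))\subset\loc(y_i/\Bbbk(x)),
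\]
and so $F=\loc(y/\Bbbk(x))\subset\loc(y_i/\Bbbk(x))$. If $y_i\in F$, this inclusion is
an equality, and for $i<s$ we get $y_{i+1}\in F$ from~\eqref{equation:closed}. As
$y_0\in F$, induction gives $Z_s'\subset\loc(y_s/\Bbbk(x))=F$.

\smallskip
\emph{Step 2: the field $\LL$.}
The point $y$ is generic on $X$ over $\Bbbk$, because $\loc(y/\Bbbk)\supset F\ni x$.
Choose $\sigma\in\Aut(\Omega/\Bbbk)$ with $\sigma x=y$. By Step~1 we have
$\sigma Z\subset F$ for every span $Z$ of a chain from $x$. Taking $Z=F$ and comparing
dimensions, we get $\sigma F=F$. Hence $F$ contains the span of every chain from $x$.
It follows that for $\tau\in\Aut(\Omega/\Bbbk)$ and $g\in G$
\begin{equation}
\label{equation:canonical}
\tau x=gx\quad\text{implies}\quad\tau F=gF,
\end{equation}
since $g^{-1}\tau F$ is then the span of a chain from $x$ and has dimension $d$.

Identify $\KK$ with $\Bbbk(x)\subset\Omega$ by evaluation at $x$, and put
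$\LL=\Bbbk_F$. By~\eqref{equation:canonical} with $g=1$, the group
$\Aut(\Omega/\KK)$ preserves $F$. So it acts trivially on $\LL$, and
$\LL\subset\KK$. For any $g\in G$ there is a $\tau$ with $\tau x=gx$, and it acts on
$\KK$ as $g^*$. Since $g$ is defined over $\Bbbk$, we have
\[
g^*\LL=\tau(\Bbbk_F)=\Bbbk_{\tau F}=\Bbbk_{gF}=\Bbbk_F=\LL .
\]

The point $y$ is generic on $F$ over $\KK$, and hence over $\LL$. The automorphism
$\sigma$ preserves $F$ and so acts trivially on $\LL$. Therefore $x=\sigma^{-1}y$ is
also generic on $F$ over $\LL$, and evaluation at $x$ identifies $\LL(F)$ with
$\LL(x)=\KK$. Moreover, every $x_i$ is generic on $F$ over $\LL$, because
$x\in Z_i\subset\loc(x_i/\LL)\subset F$.

\smallskip
\emph{Step 3: counting sections.}
Trivialize $mM$ on a non-empty open subset of $F$ defined over $\LL$; this subset
contains all the $x_i$. An $\LL$-basis of $H^0(F,mM)$ becomes a collection of
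functions $f_1,\ldots,f_N\in\LL(F)$ that are linearly independent over $\Omega$. We
use the notation of Lemma~\ref{lemma:differentiation}.

The curves $C_i$ lie in $F$. A section of $mM$ on $F_\Omega$ that vanishes to order
greater than $tm$ at $x_{i-1}$ vanishes on all of $C_i$, since otherwise
$mM\cdot C_i>tm\mult_{x_{i-1}}C_i$. Thus $W_{tm}(x_{i-1})\subset W_0(x_i)$, and
Lemma~\ref{lemma:differentiation}(2) gives
\[
W_{rtm}(x)\subset W_{(r-1)tm}(x_1)\subset\ldots\subset W_0(y).
\]
If $N>\binom{rtm+d}{d}$, then by Lemma~\ref{lemma:differentiation}(1) the space
$W_{rtm}(x)$ contains a non-zero vector $c$ with coordinates in $\Bbbk(x)$. The
non-zero function $\sum c_lf_l$ on $F_\Omega$ is then defined over $\Bbbk(x)$ and
vanishes at $y$. This is impossible, since $y$ is generic on $F$ over $\Bbbk(x)$.
As $r\le d$, we obtain~\eqref{equation:sections}.
\end{proof}

Only the following consequence will be used later. In it we regard $H^0(X,M)$ as a
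subset of the one-dimensional $\KK$-vector space of rational sections of $M$, on
which $G$ acts semilinearly.

\begin{corollary}
\label{corollary:bounded}
Let a finite group $G$ act on the function field $\KK$ of a rationally connected
variety of dimension $n\ge 1$. Then there are a smooth projective $G$-model $X$ of
$\KK$, a big, globally generated, $G$-linearized line bundle $M$ on $X$, and a
$G$-invariant subfield $\Bbbk\subset\LL\subset\KK$ with $d=\trdeg_\LL\KK\ge 1$, such
that $V=H^0(X,M)$ has the following properties.
\begin{enumerate}
\item The $\LL$-span $\LL V$ of $V$ has dimension at most $N_n$ over $\LL$.
\item If $s_0,\ldots,s_d\in V$ and the ratios $u_i=s_i/s_0$, $1\le i\le d$, are
algebraically independent over $\LL$, then $[\KK:\LL(u_1,\ldots,u_d)]\le D_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the model and the line bundle given by Lemma~\ref{lemma:adjunction}. The
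hypotheses of Lemma~\ref{lemma:small} still hold over $\Omega$, so
Proposition~\ref{proposition:fibration} applies with $t=n+2$ and gives $\LL$ and~$F$.
Since $\KK=\LL(F)$, we have $\LL V\subset H^0(F,M)$. So (1) follows from
\eqref{equation:sections} with $m=1$, because $d\le n$.

Letting $m$ grow in \eqref{equation:sections}, we get $M^d\cdot F\le (dt)^d\le D_n$.
Let $p\colon F'\to F$ be the blow up of the base ideal of $s_0,\ldots,s_d$ on $F$, and
let $q\colon F'\to\PP^d_\LL$ be the morphism defined by these sections. The line
bundles $p^*M$ and $Q=q^*\OO(1)$ are nef, and $p^*M-Q$ is effective. Hence
\[
[\KK:\LL(u_1,\ldots,u_d)]=Q^d\le (p^*M)^d=M^d\cdot F\le D_n. \qedhere
\]
\end{proof}

\section{Jordan property}
\label{section:Jordan}

We deduce Theorem~\ref{theorem:main} from the following statement, which is better
suited to induction.

\begin{theorem}
\label{theorem:valuation}
Let a finite group $G$ act on the function field $\KK$ of a rationally connected
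variety of dimension $n$. Then a subgroup of index at most $B(n)$ in $G$ preserves a
full valuation of~$\KK$.
\end{theorem}

\begin{proof}
For $n=0$ take the trivial valuation. Let $n\ge 1$, and take $M$, $V$, $\LL$ and $d$
from Corollary~\ref{corollary:bounded}. Being a subfield of $\KK$, the field $\LL$ is
the function field of a rationally connected variety, of dimension $n-d<n$. By
induction, a subgroup $H\subset G$ of index at most $B(n-1)$ preserves a full
valuation $v$ of $\LL$. Let $\OO$ be its ring and $\mm$ the maximal ideal, so that
$\OO=\Bbbk\oplus\mm$.

The $\OO$-span $\OO V$ of $V$ is a finitely generated torsion-free module over a
valuation ring. So it is free, and its rank is $\dim_\LL\LL V\le N_n$. The map
\[
V\longrightarrow\OO V/\mm V
\]
is a surjection of $\Bbbk$-linear representations of $H$. Choose an $H$-invariant
complement $U\subset V$ to its kernel. Then $\dim_\Bbbk U\le N_n$, and $\OO U=\OO V$ by
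Nakayama's lemma. In particular, $V\subset\LL U$.

By Theorem~\ref{theorem:Jordan}, a subgroup $H_1\subset H$ of index at most $I(N_n)$
acts on $U$ through an abelian group. Let $s_0,s_1,\ldots$ be a basis of $U$ made of
eigenvectors of $H_1$. Since $M$ is big and globally generated, $\KK$ is finite over
the field generated by the ratios of elements of $V$. These ratios lie in the field
generated over $\LL$ by the functions $u_i=s_i/s_0$. So we may number the basis in
such a way that $u_1,\ldots,u_d$ is a transcendence basis of $\KK$ over $\LL$. The
group $H_1$ multiplies each $u_i$ by constants from $\Bbbk^*$, and so it preserves the
field $\KK_1=\LL(u_1,\ldots,u_d)$. By Corollary~\ref{corollary:bounded}(2) we have
$[\KK:\KK_1]\le D_n$.

Define a valuation $w$ of $\KK_1$, with values in the lexicographically ordered group
$v(\LL^*)\times\ZZ^d$, by
\[
w\Bigl(\sum_\alpha a_\alpha u^\alpha\Bigr)=\min_{a_\alpha\neq 0}\bigl(v(a_\alpha),\alpha\bigr),
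\qquad a_\alpha\in\LL .
\]
The minimum is attained at a single term, so $w$ has the same residue field as $v$.
Hence $w$ is full. It is $H_1$-invariant, because $v\circ g=v$ for $g\in H_1$ by
Lemma~\ref{lemma:abelian}. Thus $H_1$ permutes the extensions of $w$ to $\KK$. These are
full, and there are at most $D_n$ of them. The stabilizer in $H_1$ of one extension has
index at most $B(n-1)\,I(N_n)\,D_n=B(n)$ in~$G$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
The group $\Bir(X)$ embeds into the group of birational selfmaps of $X$ over the
algebraic closure of the ground field, so it suffices to treat an algebraically closed
$\Bbbk$. The group $G$ acts faithfully on $\Bbbk(X)$. By Theorem~\ref{theorem:valuation}
and Lemma~\ref{lemma:abelian}, it has a subgroup $A$ of index at most $B(n)$ that embeds
into $(\Bbbk^*)^n$. So $A$ is abelian and can be generated by $n$ elements. The kernel of
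the action of $G$ on $G/A$ is a normal subgroup of $G$ contained in $A$, and its index is
at most~$B(n)!$.
\end{proof}

We also recover the fixed point theorem \cite[Theorem~4.2]{PS16} for projective
varieties and the theorem on $p$-groups \cite[Theorem~1.10]{PS16}. For the latter, a much
better bound is given in~\cite{Xu}.

\begin{corollary}
Let $X$ be a rationally connected variety of dimension~$n$.
\begin{enumerate}
\item If $X$ is projective, then every finite group acting on $X$ has a subgroup of index
at most $B(n)$ with a fixed point.
\item Over an arbitrary field of characteristic $0$, the finite $p$-subgroups of $\Bir(X)$
with $p>B(n)$ are abelian and can be generated by $n$ elements.
\end{enumerate}
\end{corollary}

\begin{proof}
The center on $X$ of a full valuation is a closed point, so (1) follows from
Theorem~\ref{theorem:valuation}. A proper subgroup of a $p$-group has index at least $p$,
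so (2) follows from Theorem~\ref{theorem:main}.
\end{proof}

\begin{remark}
One has $I(N)\le 25^{N^2}$ by \cite{Muller}, and therefore
$B(n)\le\bigl(25^{N_n^2}D_n\bigr)^n$. By the theorem of Chermak and Delgado
\cite[Theorem~1.41]{Isaacs}, a finite group with an abelian subgroup of index $j$ has a
characteristic abelian subgroup of index at most $j^2$. So $B(n)!$ may be replaced by
$B(n)^2$ in Theorem~\ref{theorem:main}. We have made no attempt to optimize these
constants.
\end{remark}

\end{document}
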